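\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Brascamp--Lieb exponents on groups of step two]{The Brascamp--Lieb exponents of the Heisenberg group and other groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the necessary conditions of Huang and Stovall for Brascamp--Lieb inequalities on the Heisenberg group are sufficient. This follows from a characterization of the Lebesgue exponents, endpoints included, for projections along arbitrary homogeneous subgroups of any nilpotent Lie group of step two, with or without a cutoff. We also obtain the full $L^p\to L^q$ range for averages over a quadratic submanifold of any dimension and codimension.
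\end{abstract}

\maketitle

\section{Introduction}

Huang and Stovall \cite{HS} extended the Heisenberg Loomis--Whitney inequality of \cite{FP} to a family of inequalities of Brascamp--Lieb type. They found necessary conditions on the exponents, proved boundedness under an extra hypothesis, and asked for the exact range. We answer this question, and then give the exact range on every group of step two.

Write the points of $\HH^n$ as $(x,y,t)\in\R^n\times\R^n\times\R$. Fix subspaces $K_1,\dots,K_m\le\R^n$, and let $\hat L_j$ and $L_j$ be the orthogonal projections onto $K_j$ and $K_j^\perp$. Set
\[
\pi_j(x,y,t):=(L_jx,y,t+\tfrac12\hat L_jx\cdot y),\qquad
\pi_{j+m}(x,y,t):=(x,L_jy,t-\tfrac12x\cdot\hat L_jy).
\]
The inequality studied in \cite{HS} is
\begin{equation}\label{E:heis}
\int_{\HH^n}\prod_{j=1}^{2m}f_j\circ\pi_j\lesssim\prod_{j=1}^{2m}\|f_j\|_{p_j}.
\end{equation}
Throughout, the $f_j$ are nonnegative, continuous and compactly supported, $p_j\in[1,\infty]$, and
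\[
\sigma:=\sum_j\frac1{p_j}-1,
\]
the sum being taken over all the exponents present.

\begin{theorem}\label{T:heis}
Inequality \eqref{E:heis} holds if and only if
\begin{equation}\tag{A}\label{A}
\sum_{j=1}^m\frac{\dim K_j}{p_j}=\sum_{j=1}^m\frac{\dim K_j}{p_{j+m}}=\sigma(n+1)
\end{equation}
and, for all mutually orthogonal $V,W\le\R^n$,
\begin{equation}\tag{C1}\label{C1}
\sum_{j=1}^m\Bigl(\frac{\dim(V\cap K_j)}{p_j}+\frac{\dim(W\cap K_j)}{p_{j+m}}\Bigr)\le\sigma(\dim V+\dim W+1).
\end{equation}
\end{theorem}

Substituting $\dim L_jV=\dim V-\dim(V\cap K_j)$ shows that these are the necessary conditions of \cite[Theorem 1.1]{HS}. There, (B1) and (B2) are the cases $W=0$ and $V=0$ of \eqref{C1}, and (C2) is \eqref{C1} with $V,W$ interchanged. The sufficiency theorem of \cite{HS} also assumes that
\begin{equation}\tag{C}\label{C}
\sum_{j=1}^m\dim(V\cap K_j)\bigl(\tfrac1{p_j}-\tfrac1{p_{j+m}}\bigr)=0\qquad\text{for all }V\le\R^n.
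\end{equation}
When the $K_j$ are distinct and nonzero, this forces $p_j=p_{j+m}$ for every $j$.

We now describe the general setting. Let $\fg=\fu\oplus\fz$ be an orthogonal sum of Euclidean spaces. Let $[\cdot,\cdot]:\fu\times\fu\to\fz$ be any skew bilinear map, extended to $\fg$ so that $\fz$ is central. The product $g\bullet g':=g+g'+\frac12[g,g']$ makes $\fg$ a group, and every simply connected nilpotent Lie group of step at most two has this form. A \emph{homogeneous subgroup} is a subspace
\[
\fh_j=\fu_j\oplus\fz_j,\qquad \fu_j\le\fu,\quad\fz_j\le\fz,\quad[\fu_j,\fu_j]\le\fz_j.
\]
Each $g$ factors uniquely as $g=s\bullet h$ with $s\in S_j:=\fh_j^\perp$ and $h\in\fh_j$, and we put $\pi_j(g):=s$. The fibers of $\pi_j$ are the left cosets of $\fh_j$. The maps in \eqref{E:heis} arise from $[(x,y),(x',y')]=x\cdot y'-y\cdot x'$ and the subgroups $K_j\times0\times0$ and $0\times K_j\times0$. Given $\fh_1,\dots,\fh_M$, we consider
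\begin{equation}\label{E:main}
\int_\Omega\prod_{j=1}^Mf_j\circ\pi_j\lesssim\prod_{j=1}^M\|f_j\|_{L^{p_j}(S_j)},
\end{equation}
where $\Omega$ is either $\fg$ or a bounded neighborhood of $0$.

A \emph{filtration} of a vector space $E$ is a chain $F_0\le F_1\le\cdots$ of subspaces with $F_a=E$ for large $a$. For $S\le E$, put
\[
\deg_FS:=\sum_{a\ge0}\bigl(\dim S-\dim(S\cap F_a)\bigr).
\]
A \emph{Lie filtration} of $\fg$ is a filtration $F_a=A_a\oplus T_a$ with $A_a\le\fu$, $T_a\le\fz$ and $[A_a,A_b]\le T_{a+b}$ for all $a,b$. Finally, let $Q(\fg):=\dim\fu+2\dim\fz$ and $Q(\fh_j):=\dim\fu_j+2\dim\fz_j$.

\begin{theorem}\label{T:main}
If $\Omega$ is a bounded neighborhood of $0$, then \eqref{E:main} holds if and only if
\begin{equation}\tag{F}\label{F}
\sigma\deg_F\fg\le\sum_{j=1}^M\frac{\deg_F\fh_j}{p_j}\qquad\text{for every Lie filtration }F.
\end{equation}
If $\Omega=\fg$, then \eqref{E:main} holds if and only if \eqref{F} holds and
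\begin{equation}\tag{S}\label{S}
\sigma Q(\fg)=\sum_{j=1}^M\frac{Q(\fh_j)}{p_j}.
\end{equation}
\end{theorem}

Condition \eqref{F} is what one gets by testing \eqref{E:main} on boxes adapted to the group law. The theorem therefore says that Knapp examples are the only obstruction, even to the strong-type endpoint bounds. It covers, in step two, the three extensions proposed in \cite{HS}: more general projections, more general groups, and cutoffs.

Condition \eqref{F} has an evident analogue for graded groups of higher step. We have not been able to decide whether that analogue is sufficient; Lemma~\ref{L:filtration} below is specific to step two. We also do not treat subgroups that are not homogeneous.

\subsection*{Prior results}
When the bracket vanishes, Theorem~\ref{T:main} reduces to the global and local finiteness criteria of Bennett--Carbery--Christ--Tao \cite{BCCT}. For one-dimensional fibers, the exponents are known up to endpoints in much greater generality \cite{TW,Stovall}. Endpoint Loomis--Whitney inequalities are known on Heisenberg groups \cite{FP}, on corank one Carnot groups \cite{YZ}, and on Reiter--Heisenberg groups \cite{MZ}. The closest result to ours is due to Huang \cite{Huang}, who used inflation maps and paraballs to characterize \eqref{E:heis} when the $K_j$ are coordinate subspaces. Related recent work includes \cite{CLL}, on projections that are homomorphisms, and \cite{Rose}, on multilinear rotational curvature.

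For Radon-like operators with fibers of intermediate dimension, Gressman has treated classes of quadratic models \cite{Gr1,Gr2}, given a testing criterion on a scaling line \cite{Gr3}, and described the operators with the best possible $L^p$ improvement \cite{Gr4}. Proposition~\ref{P:quad} below needs no nondegeneracy and gives the whole range of exponents for quadratic surfaces.

Our proof borrows several tools. The analytic input is Guth's visibility theorem \cite{Guth,CV}. Its use together with B\'ezout's theorem to prove Brascamp--Lieb type estimates comes from R.~Zhang \cite{RZ}. Continuous versions, and their combination with invariant theory in the study of Radon-like operators, are due to Gressman \cite{Gr2,Gr3}. We also use forms of the Hilbert--Mumford criterion \cite{Birkes} and of the Faltings--W\"ustholz tensor product theorem \cite{FW}, and we include their short proofs. To these we add two steps. First, the bracket is controlled along each fiber by a Gauss map of bounded degree. Second, Lemma~\ref{L:filtration} shows that this fiberwise control suffices, however the fibers intersect.

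\subsection*{Outline}
Section~\ref{S:examples} derives Theorem~\ref{T:heis} and other special cases from Theorem~\ref{T:main}. The two directions of Theorem~\ref{T:main} are proved in Sections~\ref{S:nec} and~\ref{S:suff}.

\subsection*{Notation}
We write $V\le E$ when $V$ is a subspace of $E$. Implicit constants may depend on the group, the subgroups, the exponents and $\Omega$, but never on the $f_j$. For a seminorm $N$ on a Euclidean space, we set
\[
\Delta(N):=|\{v:N(v)\le1\}|^{-1}.
\]
This is $0$ if $N$ is degenerate, and $1$ on the zero space. We identify $\fg/\fh_j$ with $S_j$. John's theorem is used in the form that every norm is comparable to a Euclidean one, with constants depending only on the dimension.

The \emph{weight} of $v\neq0$ in a filtration $F$ is the least $a$ with $v\in F_a$. A basis is \emph{adapted} to $F$ if each $F_a$ is spanned by a subset of it. The weights of a basis of $S$ sum to at least $\deg_FS$, with equality if the basis is adapted to $(F_a\cap S)_a$.

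\section{Examples}\label{S:examples}

In this section we assume Theorem~\ref{T:main}. For $V\le\fg$, put
\[
\alpha(V):=\sum_j\frac{\dim(V\cap\fh_j)}{p_j}-\sigma\dim V.
\]
Then \eqref{S} reads $\alpha(\fu)+2\alpha(\fz)=0$, and \eqref{F} reads
\begin{equation}\label{E:alpha}
\sum_{a\ge0}\bigl(\alpha(A_a)-\alpha(\fu)\bigr)+\sum_{a\ge0}\bigl(\alpha(T_a)-\alpha(\fz)\bigr)\le0.
\end{equation}

Suppose that $\sigma\ge0$, that $\fu=X\oplus Y$, and that each $\fh_j$ lies in $X$ or in $Y$. Then it is enough to check \eqref{F} on \emph{split} filtrations, those with $A_a=X_a\oplus Y_a$, $X_a\le X$ and $Y_a\le Y$. Indeed, replacing $A_a$ by $(A_a\cap X)\oplus(A_a\cap Y)$ preserves the Lie condition and each $\deg_F\fh_j$, and does not decrease $\deg_F\fg$.

\begin{proof}[Proof of Theorem~\ref{T:heis}]
Let $X$ and $Y$ be the two copies of $\R^n$. Here $\alpha(\fz)=-\sigma$, and $\alpha(V\oplus W)=\alpha(V)+\alpha(W)$ for $V\le X$, $W\le Y$. Condition \eqref{A} says that $\alpha(X)=\alpha(Y)=\sigma$. Condition \eqref{C1} says that $\alpha(V)+\alpha(W)\le\sigma$ whenever $V\perp W$. Condition \eqref{S} says that $\alpha(X)+\alpha(Y)=2\sigma$.

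Let $r$ be the weight of the center. A split filtration is Lie exactly when $X_a\perp Y_b$ for $a+b<r$. Given \eqref{S}, inequality \eqref{E:alpha} for such a filtration becomes
\begin{equation}\label{E:split}
\sum_{a\ge0}\bigl(\alpha(X_a)-\alpha(X)\bigr)+\sum_{b\ge0}\bigl(\alpha(Y_b)-\alpha(Y)\bigr)+r\sigma\le0.
\end{equation}

Assume \eqref{F} and \eqref{S}. Taking $r=1$, $X_0=V$, $Y_0=W$ and $F_1=\fg$ gives \eqref{C1}. In particular $\alpha(X),\alpha(Y)\le\sigma$, so \eqref{S} gives \eqref{A}.

Conversely, \eqref{A} implies \eqref{S} and $\sigma\ge0$. For $0\le a<r$, condition \eqref{C1} gives
\[
(\alpha(X_a)-\sigma)+(\alpha(Y_{r-1-a})-\sigma)+\sigma\le0.
\]
The remaining terms of \eqref{E:split} are nonpositive by \eqref{C1} with $W=0$ or $V=0$.
\end{proof}

\begin{exmp}
Let $m=2$, $n=2k$, $\dim K_1=\dim K_2=k$, and $K_1\cap K_2=K_1\cap K_2^\perp=0$. We claim that \eqref{E:heis} holds exactly on the closed square
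\[
\tfrac1{p_1}+\tfrac1{p_2}=\tfrac1{p_3}+\tfrac1{p_4}=\tfrac{2k+1}{3k+2},\qquad \tfrac1{p_j}\ge\tfrac k{3k+2}.
\]
The equalities are \eqref{A}, and they give $\sigma=\frac k{3k+2}$. The inequalities follow from \eqref{C1} when one of $V,W$ is $K_i$ and the other is $0$. Conversely, on the square we have $\alpha(V)\le\frac\sigma k\max_i\dim(V\cap K_i)$, and likewise for $W$. The dot product is nondegenerate on each $K_i\times K_l$, so $\dim(V\cap K_i)+\dim(W\cap K_l)\le k$ when $V\perp W$. This proves \eqref{C1}. Hypothesis \eqref{C} holds only on a diagonal of the square. The case $k=1$ contains \cite[Example 2.3]{HS}.
\end{exmp}

\begin{exmp}
Let $\dim\fz=1$ and let the $\fh_j$ be arbitrary homogeneous subgroups. Then \eqref{F} is equivalent to
\[
\alpha(V')\le\alpha(\fu)\quad\text{and}\quad\alpha(V)+\alpha(V')\le2\alpha(\fg)
\qquad\text{whenever }V\le V'\le\fu,\ [V,V']=0.
\]
For necessity, give the center weight $r=0$ and take $A=(V',\fu,\dots)$, or give it weight $r=2$ and take $A=(V,V',\fu,\dots)$. For sufficiency, pair $A_a$ with $A_{r-1-a}$ in \eqref{E:alpha}, as above.
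\end{exmp}

Our last example is convolution with a quadratic surface. Let $B:\R^k\times\R^k\to\R^l$ be symmetric and bilinear, and put
\[
\mathcal Rf(x,t):=\int_{|y|\le1}f(x-y,\,t-B(y,y))\,dy.
\]

\begin{prop}\label{P:quad}
Let $1\le p,q\le\infty$. Then $\mathcal R$ maps $L^p(\R^{k+l})$ boundedly to $L^q(\R^{k+l})$ if and only if $p\le q$ and
\[
\bigl(\tfrac1p-\tfrac1q\bigr)\deg_T\R^l\le\tfrac1q\deg_X\R^k+\bigl(1-\tfrac1p\bigr)\deg_Y\R^k
\]
for all filtrations $X,Y$ of $\R^k$ and $T$ of $\R^l$ such that $B(X_a,Y_b)\subseteq T_{a+b}$ for all $a,b$.
\end{prop}

\begin{proof}
Translation invariance makes $p\le q$ necessary. When $p\le q$, summing over unit cubes shows that boundedness is equivalent to local boundedness. Put $f_1(y,s):=f(y,s-B(y,y))$ and $f_2(x,s):=g(x,s+B(x,x))$. Then
\[
\int g\,\mathcal Rf=\int_{|x-y|\le1}f_1(y,t+B(x,y))\,f_2(x,t-B(x,y))\,dx\,dy\,dt.
\]
The integrand is that of \eqref{E:main} for the bracket $[(x,y),(x',y')]=2B(x,y')-2B(x',y)$ and the subgroups $\R^k\times0\times0$ and $0\times\R^k\times0$. With $(p_1,p_2)=(p,q')$, the stated condition is \eqref{F} for split filtrations.
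\end{proof}

\section{Necessity}\label{S:nec}

The map $(s,h)\mapsto s\bullet h$ from $S_j\times\fh_j$ to $\fg$ is a shear in the central variables. It therefore preserves Lebesgue measure, and $\pi_j$ is a polynomial of degree at most two. Also, $\pi_j$ commutes with the dilations $(u,t)\mapsto(Ru,R^2t)$. Rescaling the $f_j$ now gives three facts.
\begin{itemize}
\item Inequality \eqref{E:main} with $\Omega=\fg$ implies \eqref{S}.
\item All bounded neighborhoods $\Omega$ of $0$ give equivalent inequalities.
\item If \eqref{S} holds, the inequality for bounded $\Omega$ implies the one for $\Omega=\fg$.
\end{itemize}
It remains to show that, for bounded $\Omega$, \eqref{E:main} is equivalent to \eqref{F}.

\begin{lemma}
Inequality \eqref{E:main} implies \eqref{F}.
\end{lemma}

\begin{proof}
Let $F$ be a Lie filtration. Choose an adapted basis $(e_i)$ of $\fg$, contained in $\fu\cup\fz$, with weights $a_i$. For $0<\eps\le1$, let
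\[
E_\eps:=\Bigl\{\sum_ix_ie_i:|x_i|\le\eps^{a_i}\Bigr\}.
\]
Then $|E_\eps|\sim\eps^{\deg_F\fg}$, and an adapted basis of $\fh_j$ shows that $|E_\eps\cap\fh_j|\gtrsim\eps^{\deg_F\fh_j}$. The Lie condition gives $E_\eps\bullet E_\eps\subseteq CE_\eps$. Hence every coset of $\fh_j$ that meets $E_\eps$ meets $CE_\eps$ in a set of measure at least $|E_\eps\cap\fh_j|$. It follows that
\[
|\pi_j(E_\eps)|\lesssim\eps^{\deg_F\fg-\deg_F\fh_j}.
\]
Approximating characteristic functions from above in \eqref{E:main} gives $|E_\eps|\lesssim\prod_j|\pi_j(E_\eps)|^{1/p_j}$. Now let $\eps\to0$.
\end{proof}

\section{Sufficiency}\label{S:suff}

Assume \eqref{F}, and take $\Omega$ to be the closed unit ball $\BB$ of $\fg$. If $\sigma\le0$, then \eqref{E:main} follows from H\"older's inequality. We may therefore assume that $\sigma>0$, and we may discard the indices with $p_j=\infty$. Put
\[
w_j:=\frac1{\sigma p_j},\qquad w:=\sum_jw_j>1,\qquad\text{so that}\quad\frac1{p_j}=\frac{w_j}{w-1}.
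\]

We will deduce \eqref{E:main} from an inequality about norms on finite-dimensional spaces. If $N$ is a norm on a direct sum $E_1\oplus E_2$, let $N'$ be its restriction to $E_1$, and let
\[
N''(t):=\inf_{u\in E_1}N(u+t),\qquad t\in E_2.
\]
By John's theorem, $\Delta(N)\sim\Delta(N')\Delta(N'')$. We use this notation for the sums $\fu\oplus\fz$, $\fu_j\oplus\fz_j$ and $\fu/\fu_j\oplus\fz/\fz_j$. Norms on quotient spaces are also regarded as seminorms upstairs.

\begin{prop}\label{P:norms}
Let $N$, $\nu_j$ and $\beta_j$ be norms on $\fg$, $\fh_j$ and $\fg/\fh_j$, respectively. Suppose that $|\cdot|\le N$ and $\beta_j\le N$ on $\fg$, that $N\le\nu_j$ on $\fh_j$, and that
\begin{equation}\label{E:bracket}
\beta_j''([v,y])\le\nu_j(v)N(y),\qquad v\in\fu_j,\ y\in\fu.
\end{equation}
Then, with a constant independent of the norms,
\begin{equation}\label{E:norms}
\prod_j\Delta(\beta_j)^{w_j}\lesssim\Delta(N)^{w-2}\prod_j\Delta(\nu_j)^{w_j}.
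\end{equation}
\end{prop}

We first construct such norms at each point of $\BB$ and deduce the theorem. The proposition is proved afterwards.

\subsection{Crossing fields}
For a polynomial $P$ on $\R^d$, let $Z_P:=\{P=0,\ \nabla P\ne0\}$. This hypersurface has unit normal $\mathbf n$ and surface measure $dy$. We use the following theorem of Guth \cite{Guth}, in the form given in \cite[Theorem 3]{CV}.

\begin{theorem}[\cite{Guth,CV}]\label{T:guth}
Let $H\ge0$ be a finitely supported function on the lattice of unit cubes in $\R^d$. There is a random nonzero polynomial $P$, of degree at most $C_d(\sum_QH(Q))^{1/d}$, such that for every cube $Q$ the norm
\[
v\mapsto|v|+\EE\int_{Z_P\cap Q}|v\cdot\mathbf n(y)|\,dy
\]
has $\Delta\ge c_dH(Q)$.
\end{theorem}

In \cite{CV}, $P$ is uniformly distributed in a small ball in the unit sphere of the space of polynomials. By Sard's theorem, almost surely all of its zeros are regular. The case $d=1$ is elementary.

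A \emph{crossing field} on $\R^d$ is a family of seminorms
\[
\cK_x(v)=\frac1D\,\EE\int_{Z_P}\eta(x-y)\,|v\cdot\mathbf n(y)|\,dy,\qquad x\in\R^d.
\]
Here $D\ge1$ is an integer, $P$ is a random nonzero polynomial of degree at most $D$, and $\eta\ge0$ is continuous and compactly supported with $\int\eta=1$. The area of $Z_P$ in a fixed ball is $O(D)$, so $\cK_x$ is finite and continuous in $x$.

On any bounded set, the Euclidean norm is at most a constant multiple of a crossing field. To see this, let $P$ be a random coordinate function and let $\eta$ be positive on a large ball.

\begin{lemma}\label{L:vis}
Let $\psi\ge0$ be continuous and compactly supported on $\R^d$, with $\int\psi\le1$. There is a crossing field $\cK$ with $\Delta(|\cdot|+\cK_x)\ge c_d\,\psi(x)$ for all $x$.
\end{lemma}

\begin{proof}
Choose $\delta\le1$ so small that $\sum_Q\sup_Q\psi\le2\delta^{-d}$, where $Q$ runs over the lattice of cubes of side $\delta$. Apply Theorem~\ref{T:guth}, rescaled to this lattice, with $H(Q)=\sup_Q\psi$. We obtain $P$ of degree at most $D\sim\delta^{-1}$ such that the norm
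\[
|v|+\delta^{1-d}\,\EE\int_{Z_P\cap Q}|v\cdot\mathbf n|\,dy
\]
has $\Delta\gtrsim\sup_Q\psi$. Choose $\eta\gtrsim\delta^{-d}$ on $[-\delta,\delta]^d$. For $x\in Q$, the second term above is then $\lesssim\cK_x(v)$.
\end{proof}

A \emph{rational map of degree at most $r$} is a map $\Theta:\R^k\to\R^d$ obtained by dividing a vector of polynomials by a scalar polynomial, all of degree at most $r$. We define
\[
(\Theta^*\cK)_x(v):=\cK_{\Theta(x)}(d\Theta(x)v),
\]
and we set this equal to $0$ where the denominator vanishes.

\begin{lemma}\label{L:bezout}
Let $\Theta_i:\R^k\to\R^{d_i}$, $1\le i\le l$, be rational maps of degree at most $r$, and let $\cK^i$ be crossing fields on $\R^{d_i}$. Then
\[
\int_{\R^k}\Delta\Bigl(\sum_{i=1}^l(\Theta_i^*\cK^i)_x\Bigr)dx\le C(k,l,r).
\]
\end{lemma}

\begin{proof}
For each $x$, the seminorm in question has the form $\int|\xi\cdot v|\,d\mu(\xi)$. It is the support function of a zonoid, whose volume is
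\[
\frac{2^k}{k!}\int|\det(\xi_1,\dots,\xi_k)|\,d\mu(\xi_1)\cdots d\mu(\xi_k).
\]
Its unit ball is the polar of that zonoid. By John's theorem, $\Delta$ is at most a constant multiple of the displayed integral.

Expand the integral into $l^k$ terms. After relabeling, with repetitions allowed, each term contributes
\[
\frac1{D_1\cdots D_k}\,\EE\int_{\R^k}\int_{Z_{P_1}\times\dots\times Z_{P_k}}\prod_{i=1}^k\eta_i(\Theta_i(x)-y_i)\,\bigl|\det\bigl(\mathbf n(y_i)\cdot\partial_{i'}\Theta_i(x)\bigr)_{i,i'}\bigr|\,dy\,dx,
\]
where the $P_i$ are independent. The last factor is the Jacobian of the equidimensional map $(x,y)\mapsto(\Theta_i(x)-y_i)_i$. By the area formula, the integral in $(x,y)$ is an average over $\tau$, with density $\prod_i\eta_i(\tau_i)$, of the number of nondegenerate solutions $x$ of
\[
P_i(\Theta_i(x)-\tau_i)=0,\qquad1\le i\le k.
\]
After clearing denominators, B\'ezout's theorem bounds this number by $r^kD_1\cdots D_k$.
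\end{proof}

\subsection{Proof of Theorem~\ref{T:main}, assuming Proposition~\ref{P:norms}}
Replace $f_j$ by $f_j^{1/p_j}$ and normalize so that $\int f_j=1$. We must bound
\[
I:=\int_\BB f,\qquad f:=\prod_j(f_j\circ\pi_j)^{1/p_j}.
\]
Clearly $I<\infty$, and we may assume that $I>0$.

We work in the left-invariant frame. For $g,v\in\fg$, put
\[
\Lambda_gv:=v+\tfrac12[g,v],\qquad\Lambda^j_g:=d\pi_j(g)\circ\Lambda_g.
\]
The map $\Lambda_g$ is unipotent, and $\Lambda^j_g$ vanishes on $\fh_j$. Since $h\bullet v=(v+[h,v])\bullet h$, we have
\begin{equation}\label{E:transport}
\Lambda^j_{s\bullet h}v=\Lambda^j_s(v+[h,v]),\qquad s\in S_j,\ h\in\fh_j.
\end{equation}
On $S_j$, the map $\Lambda^j_s$ is $\Lambda_s$ followed by orthogonal projection to $S_j$, so it is unipotent. The map $v\mapsto v+[h,v]$ is unipotent and preserves $\fh_j$. Thus each $\Lambda^j_g$ induces a volume-preserving isomorphism $\fg/\fh_j\to S_j$.

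Apply Lemma~\ref{L:vis} to $f_j$ to obtain a crossing field $\cK^j$ on $S_j$. Apply it also to $f/(2I)$, multiplied by a suitable cutoff equal to $1$ on $\BB$, to obtain a crossing field $\cK^0$ on $\fg$. For each $g$, define
\begin{align*}
\beta_{j,g}(v)&:=|\Lambda^j_gv|+\cK^j_{\pi_j(g)}(\Lambda^j_gv),&&v\in\fg,\\
N_g(v)&:=|v|+\cK^0_g(\Lambda_gv)+\textstyle\sum_j\beta_{j,g}(v),&&v\in\fg,\\
\gamma_{j,g}(v)&:=\sup\{\beta_{j,g}''([v,y]):y\in\fu,\ \beta_{j,g}(y)\le1\},&&v\in\fh_j,\\
\nu_{j,g}(v)&:=N_g(v)+\gamma_{j,g}(v),&&v\in\fh_j.
\end{align*}
The supremum is finite because $[\fh_j,\fu_j]\le\fz_j$. The norms $N_g,\nu_{j,g},\beta_{j,g}$ depend continuously on $g$ and satisfy the hypotheses of Proposition~\ref{P:norms}. By construction,
\begin{equation}\label{E:lower}
\Delta(\beta_{j,g})\gtrsim f_j(\pi_j(g)),\qquad\Delta(N_g)\gtrsim f(g)/I,\qquad g\in\BB.
\end{equation}

For $g\in\BB$, $N_g(v)$ is at most a constant times a sum of boundedly many pullbacks of crossing fields, evaluated at $\Lambda_gv$. The maps involved are the identity and the $\pi_i$. Lemma~\ref{L:bezout} therefore gives
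\begin{equation}\label{E:upper}
\int_\BB\Delta(N_g)\,dg\lesssim1.
\end{equation}
The next lemma is the corresponding bound on the fibers.

\begin{lemma}\label{L:gauss}
Uniformly in $s\in S_j$,
\[
\int_{\{h\in\fh_j:\ s\bullet h\in\BB\}}\Delta(\nu_{j,s\bullet h})\,dh\lesssim1.
\]
\end{lemma}

\begin{proof}
Fix $s$, and write $g=s\bullet h$. The map $\Lambda_h$ is unipotent on $\fh_j$, and the differential of $h\mapsto s\bullet h$ sends $\Lambda_hv$ to $\Lambda_gv$. By Lemma~\ref{L:bezout}, it suffices to dominate $\nu_{j,g}(v)$ by a bounded sum of pullbacks of crossing fields, evaluated at $\Lambda_hv$, under rational maps of $h$ of bounded degree. For $N_g$ we use the maps $h\mapsto s\bullet h$ and $h\mapsto\pi_i(s\bullet h)$. It remains to treat $\gamma_{j,g}$.

Choose a Euclidean norm $\|\cdot\|$ on $E:=\fg/\fh_j$ comparable to $\beta_{j,s}$. Let $y_1,\dots,y_\ell\in\fu$ represent a basis of $\fu/\fu_j$; if $\ell=0$, then $\gamma_{j,g}=0$. Let $Y(h)$ be the matrix whose columns are the vectors $y_i+[h,y_i]$, written in an orthonormal basis of $(E,\|\cdot\|)$. It is affine in $h$ and has rank $\ell$. Call its range $W_h$. By \eqref{E:transport}, for $y=\sum_i\xi_iy_i$ and $t\in\fz$,
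\begin{equation}\label{E:dist}
\beta_{j,g}(y)\sim\|Y(h)\xi\|,\qquad\beta_{j,g}''(t)\sim\operatorname{dist}(t,W_h).
\end{equation}

For each set $J$ of $\ell$ rows, let $Y_J$ be the corresponding square submatrix, and put $\Gamma_J:=YY_J^{-1}$. Unless $\det Y_J$ vanishes identically, this is a rational map of $h$ of degree at most $\ell$. Given $h$, choose $J$ to maximize $|\det Y_J(h)|$. By Cramer's rule, the entries of $\Gamma_J(h)$ then lie in $[-1,1]$.

Differentiate $Y=\Gamma_JY_J$ in the direction $\Lambda_hv$. Since $[\Lambda_hv,y]=[v,y]$, we obtain, in $E$,
\[
[v,y]=\dot Y\xi=\dot\Gamma_JY_J\xi+\Gamma_J\dot Y_J\xi.
\]
The last term lies in $W_h$, and $|Y_J\xi|\le\|Y\xi\|$. By \eqref{E:dist},
\[
\gamma_{j,g}(v)\lesssim|\dot\Gamma_J|\lesssim\sum_{J'}(\Gamma_{J'}^*\cK)_h(\Lambda_hv),
\]
where $\cK$ is a fixed crossing field that dominates the Euclidean norm, up to a constant, on the matrices with entries in $[-1,1]$. The coefficients of the $\Gamma_{J'}$ depend on $s$ and $f_j$, but their number and degrees are bounded.
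\end{proof}

Put $G_j(g):=f_j(\pi_j(g))\,\Delta(\nu_{j,g})$. By Lemma~\ref{L:gauss} and Fubini's theorem, $\int_\BB G_j\lesssim1$. By \eqref{E:lower} and \eqref{E:norms}, on $\BB$ we have
\[
f^{2w-2}=\prod_j(f_j\circ\pi_j)^{2w_j}\lesssim\Delta(N)^{w-2}\prod_jG_j^{w_j}.
\]
Multiplying by $f\lesssim I\,\Delta(N)$ gives
\[
f^{2w-1}\lesssim I\,\Delta(N)^{w-1}\prod_jG_j^{w_j}.
\]
The exponents of $\Delta(N)$ and the $G_j$ are positive and sum to $2w-1$. H\"older's inequality and \eqref{E:upper} now yield $I\lesssim I^{1/(2w-1)}$. Since $2w-1>1$, we conclude that $I\lesssim1$. \qed

\subsection{From norms to filtrations}
The following version of the Hilbert--Mumford criterion reduces Proposition~\ref{P:norms} to a statement about dimensions. The compactness argument is classical; compare \cite{Birkes}.

Let $E_1,\dots,E_q$ be Euclidean spaces. Let $\mathcal T$ be a finite set of multilinear maps, each from a product of some of the $E_i$ to one of the $E_i$ or to $\R$. A \emph{weighting} is a choice of a basis of each $E_i$ and of an integer weight for each basis vector. The basis vector $1$ of $\R$ has weight $0$. The weighting is \emph{compatible} if every map in $\mathcal T$ sends each tuple of basis vectors of total weight $a$ into the span of the basis vectors of weight at most $a$. We write $d(E_i)$ for the sum of the weights on $E_i$.

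\begin{lemma}\label{L:HM}
Let $\theta_1,\dots,\theta_q\in\R$, and suppose that $\sum_i\theta_id(E_i)\le0$ for every compatible weighting. Then $\prod_i\Delta(N_i)^{\theta_i}\lesssim1$, uniformly over all norms $N_i$ on the $E_i$ for which the maps in $\mathcal T$ have norm at most $1$.
\end{lemma}

\begin{proof}
By John's theorem and the spectral theorem, each $N_i$ is comparable to a norm $(\sum_\iota e^{2a_\iota}x_\iota^2)^{1/2}$. Here the $x_\iota$ are coordinates in an orthonormal basis of $E_i$, and $a_\iota\in\R$. Thus $\sum_i\theta_i\log\Delta(N_i)=\theta(a)+O(1)$, where $\theta$ is the linear form that equals $\sum_i\theta_id(E_i)$ on integer weights.

Each coefficient $\tau^{\iota_0}_{\iota_1\dots\iota_l}$ of a map $\tau\in\mathcal T$ in these bases satisfies
\[
|\tau^{\iota_0}_{\iota_1\dots\iota_l}|\,e^{L(a)}\lesssim1,\qquad L(a):=a_{\iota_0}-a_{\iota_1}-\dots-a_{\iota_l}.
\]
By compactness, it suffices to treat orthonormal bases close to a fixed choice. Let $\mathcal L$ be the set of forms $L$ whose coefficients are nonzero for that choice. These coefficients are bounded away from zero nearby, so $L(a)\le C$ for all $L\in\mathcal L$.

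By hypothesis, $\theta\le0$ at the integer points of the rational cone $\{L\le0\text{ for all }L\in\mathcal L\}$, and hence on the whole cone. By Farkas' lemma, $\theta$ is a nonnegative combination of the forms in $\mathcal L$. Therefore $\theta(a)\le C'$.
\end{proof}

If $\mathcal T$ contains the coordinate functionals of $E_i$, then every compatible weighting is nonnegative on $E_i$. It then defines a filtration $F$ with $d(E_i)=\deg_FE_i$.

We next collect some facts about a finite family $\mathcal B=(B_i,\omega_i)$ of subspaces $B_i\le E$ with weights $\omega_i>0$. Put
\[
\chi(V):=\sum_i\omega_i\dim(V\cap B_i)-\dim V,\qquad V\le E.
\]
Say that $V$ is \emph{covered} by $\mathcal B$ if $\chi(K)\le\chi(V)$ for all $K\le V$. Equivalently,
\[
\dim(V/K)\le\sum_i\omega_i\dim\bigl(((V\cap B_i)+K)/K\bigr)\qquad\text{for all }K\le V.
\]
The second form shows that covering persists when the $B_i$ are enlarged, and that it passes to images under linear maps.

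Since $\chi(V+V')+\chi(V\cap V')\ge\chi(V)+\chi(V')$, the function $\chi$ has a largest maximizer $V(\mathcal B)$. This space is covered. By the same inequality, it contains every covered subspace. In particular, $V(\mathcal B)$ increases with the $B_i$.

The next lemma is a case of the tensor product theorem of \cite{FW}.

\begin{lemma}\label{L:tensor}
Let $V$ and $V'$ be covered by $(B_j,w_j)$ and $(B_j',w_j)$, where $B_j\le V$ and $B_j'\le V'$. Then $V\otimes V'$ is covered by each of the following families:
\begin{enumerate}
\item[(i)] the spaces $B_j\otimes V'$, with weights $w_j$;
\item[(ii)] the spaces $B_j\otimes V'+V\otimes B_j'$ together with the spaces $B_j\otimes B_j'$, all with weights $w_j/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every filtration $F$ of $V$,
\[
\deg_FV-\sum_jw_j\deg_FB_j=\sum_{a\ge0}\bigl(\chi(F_a)-\chi(V)\bigr)\le0.
\]
Fix an inner product $\mathsf q_0$ on $V$. Apply Lemma~\ref{L:HM} to the inclusions $B_j\to V$ and the coordinate functionals of $V$. It shows that
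\[
\Psi(\mathsf q):=\sum_jw_j\log\det(\mathsf q|_{B_j})-\log\det\mathsf q
\]
is bounded below on the inner products $\mathsf q\ge\mathsf q_0$. Hence, for $0<\eps<1$, the function $\Psi+\eps\log\det$ attains its minimum on that set. At a minimizer $\mathsf q$, its derivative in every positive semidefinite direction is nonnegative. This says that
\[
\sum_jw_j\Pi_{B_j}\ge(1-\eps)\operatorname{Id},
\]
where $\Pi$ denotes $\mathsf q$-orthogonal projection. Choose an inner product on $V'$ in the same way, and give $V\otimes V'$ the product inner product.

We have
\[
\Pi_{B_j\otimes V'+V\otimes B_j'}+\Pi_{B_j\otimes B_j'}=\Pi_{B_j}\otimes\operatorname{Id}+\operatorname{Id}\otimes\Pi_{B_j'}.
\]
So for either family, the weighted sum of the orthogonal projections is at least $(1-\eps)\operatorname{Id}$. Given $K\le V\otimes V'$, take the trace against $\Pi_{K^\perp}$ and use $\operatorname{tr}(\Pi_{K^\perp}\Pi_B)\le\dim((B+K)/K)$. Letting $\eps\to0$ gives the covering inequality.
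\end{proof}

\subsection{Construction of a Lie filtration}
Let
\[
\phi(V):=\sum_jw_j\dim(V\cap\fh_j)-\dim V,\qquad V\le\fg.
\]
For a filtration $A$ of $\fu$, put
\[
\Phi(A):=\deg_A\fu-\sum_jw_j\deg_A\fu_j=\sum_{a\ge0}\bigl(\phi(A_a)-\phi(\fu)\bigr).
\]
Define $\Phi(T)$ in the same way for a filtration $T$ of $\fz$. Condition \eqref{F} says that $\Phi(A)+\Phi(T)\le0$ whenever $A\oplus T$ is a Lie filtration. The following lemma bounds the same quantity when the bracket is controlled only along each subgroup separately.

\begin{lemma}\label{L:filtration}
Let $A$ be a filtration of $\fu$, let $A^j$ be a filtration of $\fu_j$, and let $T$ and $T^j$ be filtrations of $\fz$. Suppose that, for all $a,b\ge0$,
\[
A^j_a\le A_a,\qquad T_a+\fz_j\le T^j_a,\qquad[A^j_b,A_a]\le T^j_{a+b}.
\]
Put
\[
\lambda_j:=\sum_{a\ge0}\dim\bigl((A_a\cap\fu_j)/A^j_a\bigr),\qquad
\mu_j:=\sum_{a\ge0}\dim\bigl(T^j_a/(T_a+\fz_j)\bigr).
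\]
Then
\[
2\Phi(A)+2\Phi(T)\le\sum_jw_j(\lambda_j+\mu_j).
\]
\end{lemma}

\begin{proof}
We construct a Lie filtration $\tilde A\oplus\tilde T$ such that
\begin{equation}\label{E:goal}
\Phi(\tilde A)\ge2\Phi(A)-\sum_jw_j\lambda_j,\qquad
\Phi(\tilde T)\ge2\Phi(T)-\sum_jw_j\mu_j.
\end{equation}
The lemma then follows from \eqref{F}. Fix $r\ge1$ such that $A_r=\fu$, $T_r=\fz$, and $A^j_r=\fu_j$ for all $j$.

\smallskip
\emph{Step 1: the first layer.}
For $a,b\ge0$ and $V\le\fu$, let
\[
\chi_{a,b}(V):=\sum_jw_j\dim(V\cap A_a\cap A^j_b)-\dim V.
\]
Let $x_{a,b}$ be the maximum of $\chi_{a,b}$, and let $V_{a,b}$ be its largest maximizer. These spaces increase in $a$ and in $b$. Also $V_{a,b}\le A_a$, since otherwise intersecting with $A_a$ would increase $\chi_{a,b}$.

Applying \eqref{F} to the Lie filtration $(V\oplus\fz,\fg,\fg,\dots)$ gives $\phi(V)\le\phi(\fu)$ for all $V\le\fu$. Hence $V_{r,r}=\fu$. Thus
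\[
\tilde A_c:=\sum_{a+b=c}V_{a,b}
\]
defines a filtration, with $\tilde A_{2r}=\fu$.

Fix $c$. For $0\le k\le c$, put
\begin{gather*}
V_k:=V_{c-k,k},\qquad B^j_k:=V_k\cap A^j_k,\qquad
R_k:=\sum_{i\le k}V_i,\qquad R^j_k:=\sum_{i\le k}B^j_i,\\
y_k:=\sum_jw_j\dim R^j_k-\dim R_k.
\end{gather*}
Then $y_0=x_{c,0}$. For $k\ge1$,
\[
y_k=y_{k-1}+x_{c-k,k}-\Bigl(\sum_jw_j\dim(R^j_{k-1}\cap B^j_k)-\dim(R_{k-1}\cap V_k)\Bigr).
\]
We have $R^j_{k-1}\cap B^j_k\le(R_{k-1}\cap V_k)\cap A_{c-k}\cap A^j_{k-1}$, so the expression in parentheses is at most $x_{c-k,k-1}$. Since $R_c=\tilde A_c$ and $R^j_c\le\tilde A_c\cap\fu_j$, it follows that
\[
\phi(\tilde A_c)\ge y_c\ge\sum_{a+b=c}x_{a,b}-\sum_{a+b=c-1}x_{a,b}.
\]
Summing over $0\le c\le2r-1$ gives
\[
\Phi(\tilde A)\ge\sum_{a+b=2r-1}\bigl(x_{a,b}-\phi(\fu)\bigr).
\]
In each term, exactly one of $a,b$ is less than $r$. If $a<r$, then $x_{a,b}\ge\chi_{a,b}(A_a)=\phi(A_a)$. If $b<r$, then
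\[
x_{a,b}\ge\chi_{a,b}(A_b)=\phi(A_b)-\sum_jw_j\dim\bigl((A_b\cap\fu_j)/A^j_b\bigr).
\]
Adding these bounds proves the first inequality in \eqref{E:goal}.

\smallskip
\emph{Step 2: the center.}
For $0\le c<r$, let $\mathcal B_c$ be the family $(T^j_c,w_j)$. Let $\mathcal B_c'$ consist of the spaces $T^j_c$ together with the spaces $\fz_j$, all with weights $w_j/2$. Put $I_c:=V(\mathcal B_c)$ and $J_c:=V(\mathcal B'_c)$, and put $I_c=J_c:=\fz$ for $c\ge r$. Both $I$ and $J$ are filtrations of $\fz$.

For $c<r$ and $K\le\fz$, let
\[
\rho(K):=\sum_jw_j\bigl(\dim(K\cap T^j_c)-\dim(K\cap\fz_j)\bigr).
\]
Then $I_c$ maximizes $\phi+\rho$ and $J_c$ maximizes $2\phi+\rho$. Therefore
\[
2\phi(T_c)+\rho(T_c)\le2\phi(J_c)+\rho(J_c)\le\phi(J_c)+\phi(I_c)+\rho(I_c).
\]
Moreover,
\[
\rho(I_c)\le\sum_jw_j\dim(T^j_c/\fz_j),\qquad
\rho(T_c)=\sum_jw_j\dim\bigl((T_c+\fz_j)/\fz_j\bigr).
\]
Summing over $c<r$ gives $\Phi(I)+\Phi(J)\ge2\Phi(T)-\sum_jw_j\mu_j$.

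Now define
\[
\tilde T_c:=\sum_{a+b=c}I_a\cap J_b.
\]
Any two filtrations of a vector space have a common adapted basis. Using such a basis of $\fz$, and then one of $\fz_j$, we find that
\[
\deg_{\tilde T}\fz=\deg_I\fz+\deg_J\fz,\qquad\deg_{\tilde T}\fz_j\le\deg_I\fz_j+\deg_J\fz_j.
\]
Thus $\Phi(\tilde T)\ge\Phi(I)+\Phi(J)$, which proves the second inequality in \eqref{E:goal}.

\smallskip
\emph{Step 3: the Lie condition.}
Let $V:=V_{a,b}$ and $V':=V_{a',b'}$, and put $c:=b+a'$ and $c':=a+b'$. We must show that $[V,V']\le\tilde T_{c+c'}$. By skew-symmetry, we may assume that $c\le c'$.

The spaces $V$ and $V'$ are covered by $B_j:=V\cap A^j_b$ and $B'_j:=V'\cap A^j_{b'}$, respectively, with weights $w_j$. Since $V\le A_a$ and $V'\le A_{a'}$, the hypotheses give
\[
[B_j,V']\le T^j_c\le T^j_{c'},\qquad[V,B_j']\le T^j_{c'},\qquad[B_j,B'_j]\le\fz_j.
\]
Apply Lemma~\ref{L:tensor} and take images under the bracket $V\otimes V'\to\fz$. If $c<r$, part (i) shows that $[V,V']$ is covered by $\mathcal B_c$, so $[V,V']\le I_c$. If $c'<r$, part (ii) shows that $[V,V']$ is covered by $\mathcal B'_{c'}$, so $[V,V']\le J_{c'}$. Both inclusions are trivial for indices at least $r$. Hence $[V,V']\le I_c\cap J_{c'}\le\tilde T_{c+c'}$.
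\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:norms}]
Equip the spaces
\[
\fu,\quad\fz,\quad\fu_j,\quad\fz_j,\quad\fu/\fu_j,\quad\fz/\fz_j
\]
with the norms $N',N'',\nu_j',\nu_j'',\beta_j',\beta_j''$, respectively. Let $\mathcal T$ consist of the inclusions $\fu_j\to\fu$ and $\fz_j\to\fz$, the quotient maps $\fu\to\fu/\fu_j$ and $\fz\to\fz/\fz_j$, the brackets $\fu_j\times\fu\to\fz/\fz_j$, and orthonormal coordinate functionals on $\fu$ and $\fz$. By the hypotheses of the proposition, all of these maps have norm at most $1$.

Given a weighting, write $d(\fg):=d(\fu)+d(\fz)$, and define $d(\fh_j)$ and $d(\fg/\fh_j)$ similarly. By Lemma~\ref{L:HM}, inequality \eqref{E:norms} will follow if every compatible weighting satisfies
\begin{equation}\label{E:weights}
2d(\fg)\le\sum_jw_j\bigl(d(\fh_j)+d(\fg)-d(\fg/\fh_j)\bigr).
\end{equation}

The weights on $\fu$ and $\fz$ are nonnegative, and hence so are those on $\fu_j$ and $\fz_j$. Let $A$, $T$ and $A^j$ be the resulting filtrations of $\fu$, $\fz$ and $\fu_j$. For $a\ge0$, let $T^j_a$ be the preimage in $\fz$ of the span of the basis vectors of $\fz/\fz_j$ of weight at most $a$. Compatibility gives the hypotheses of Lemma~\ref{L:filtration}. It also gives
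\begin{align*}
d(\fu_j)&=\deg_A\fu_j+\lambda_j,&d(\fu/\fu_j)&\le\deg_A\fu-\deg_A\fu_j,\\
d(\fz_j)&\ge\deg_T\fz_j,&d(\fz/\fz_j)&\le\deg_T\fz-\deg_T\fz_j-\mu_j.
\end{align*}
(Negative weights on the quotients only decrease the left sides in the second column.) Consequently, the left side of \eqref{E:weights} minus its right side is at most
\[
2\Phi(A)+2\Phi(T)-\sum_jw_j(\lambda_j+\mu_j).
\]
This is nonpositive by Lemma~\ref{L:filtration}. The proposition follows, and with it Theorem~\ref{T:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCCT} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao, \emph{Finite bounds for H\"older--Brascamp--Lieb multilinear inequalities}, Math. Res. Lett. 17 (2010), 647--666.

\bibitem{Birkes} D.~Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971), 459--475.

\bibitem{CV} A.~Carbery and S.~I.~Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. 264 (2013), 1643--1663; theorem numbering as in arXiv:1205.6371.

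\bibitem{CLL} M.~G.~Cowling, J.~Li and C.-W.~Liang, \emph{The Brascamp--Lieb inequality on compact Lie groups and its extinction on homogeneous Lie groups}, arXiv:2602.10647.

\bibitem{FW} G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.

\bibitem{FP} K.~F\"assler and A.~Pinamonti, \emph{Loomis--Whitney inequalities in Heisenberg groups}, Math. Z. 301 (2022), 1983--2010.

\bibitem{Gr1} P.~T.~Gressman, \emph{Generalized curvature for certain Radon-like operators of intermediate dimension}, arXiv:1609.02972.

\bibitem{Gr2} P.~T.~Gressman, \emph{$L^p$-improving estimates for Radon-like operators and the Kakeya--Brascamp--Lieb inequality}, arXiv:2008.01886.

\bibitem{Gr3} P.~T.~Gressman, \emph{Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.

\bibitem{Gr4} P.~T.~Gressman, \emph{Local curvature of maximally nondegenerate Radon-like transforms}, arXiv:2303.03325.

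\bibitem{Guth} L.~Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. 205 (2010), 263--286.

\bibitem{Huang} K.~Huang, \emph{Finner-like inequalities in the Heisenberg group}, arXiv:2603.17147.

\bibitem{HS} K.~Huang and B.~Stovall, \emph{Inequalities of Brascamp--Lieb type on the Heisenberg group}, arXiv:2401.02510.

\bibitem{MZ} S.-C.~Mao and Y.~Zhang, \emph{Loomis--Whitney inequalities on Reiter--Heisenberg groups}, arXiv:2609.10091.

\bibitem{Rose} A.~Rose, \emph{A multilinear version of Phong--Stein rotational curvature}, arXiv:2612.00843.

\bibitem{Stovall} B.~Stovall, \emph{$L^p$ improving multilinear Radon-like transforms}, Rev. Mat. Iberoam. 27 (2011), 1059--1085.

\bibitem{TW} T.~Tao and J.~Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. 16 (2003), 605--638.

\bibitem{RZ} R.~Zhang, \emph{The endpoint perturbed Brascamp--Lieb inequalities with examples}, Anal. PDE 11 (2018), 555--581.

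\bibitem{YZ} Y.~Zhang, \emph{Loomis--Whitney inequalities on corank 1 Carnot groups}, Ann. Fenn. Math. 49 (2024).

\end{thebibliography}

\end{document}
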